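\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{open}{Open Problem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1_L}
\newcommand{\eps}{\varepsilon}
\newcommand{\va}{\varphi}

\title{Global Boundary Controllability of Generalized Korteweg-de Vries Equations on a Bounded Domain with a Single Input}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $y_t+y_{xxx}+f(y)_x=0$ on a finite interval, where $f$ is any real polynomial of degree $d\ge3$. Two of the three boundary conditions are homogeneous. The third, at the right end, is the only control. We prove that the system is \emph{globally exactly controllable in arbitrarily short time}: any two $H^3$ states satisfying the homogeneous conditions can be joined by a strong solution. There is no restriction on the size of the states, on the length of the interval, or on the sign and degree of the leading term. When $d\ge4$ the solution can also be kept arbitrarily close in $L^p$, $p<d$, to any prescribed function of $(x,t)$. The first statement is false in general for $d=2$, and the second is false for $p=d$. The proof uses short waves sent in from the boundary, whose resonant interactions act as an interior control.
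\end{abstract}

{\bf AMS subject classifications.} 93B05, 35Q53, 93C20

\section{Introduction}

The subject of this paper is the boundary control of the generalized Korteweg-de Vries equation
\begin{equation}\label{eq}
y_t+y_{xxx}+f(y)_x=0,\qquad (x,t)\in(0,L)\times(0,T),
\end{equation}
where $f(y)=f_dy^d+\dots+f_1y$ is a real polynomial with $f_d\neq0$. The choice $f=y+y^2/2$ gives the KdV equation, and $d=3$ gives the modified KdV and Gardner equations. For $d\ge5$ the equation is $L^2$-critical or supercritical. Two sets of boundary conditions are in common use:
\begin{align}
&y(0,t)=g_1(t),\quad y(L,t)=g_2(t),\quad y_x(L,t)=g_3(t),\label{D}\\
&y(0,t)=h_1(t),\quad y_x(L,t)=h_2(t),\quad y_{xx}(L,t)=h_3(t).\label{N}
\end{align}
The second set is due to Colin and Ghidaglia \cite{CG}. Its exact controllability was studied by Cerpa, Rivas and Zhang \cite{CRZ}, whose paper is our starting point.

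We always take $g_1=h_1=0$ and use just one input at the right end. All such choices can be written as
\begin{equation}\label{bc}
y(0,t)=0,\qquad \partial_x^jy(L,t)=0,\qquad By(\cdot,t)=h(t),
\end{equation}
with $j\in\{0,1,2\}$, where $B\va=\va'(L)$ if $j=0,2$ and $B\va=\va(L)$ if $j=1$. The input is $g_3$ for $j=0$, $h_2$ for $j=2$, and $g_2$ for $j=1$. The case $j=1$ also covers the input $h_3$, which is read off as the trace $y_{xx}(L,\cdot)$. For a time interval $I$ we put $\cU(I)=L^2(I)$ if $j=0,2$ and $\cU(I)=H^{1/3}(I)$ if $j=1$.

\medskip
{\bf Global Control Problem:} \emph{For arbitrary $L,T>0$ and states $y_0,y_T$ of arbitrary size, is there an input $h$ that drives \eqref{eq}, \eqref{bc} from $y_0$ to $y_T$ in time $T$?}
\medskip

Earlier work is mostly about the KdV equation and small states; see the survey \cite{RZ}. The basic result is the following.

\medskip\noindent
{\bf Theorem A} (Rosier \cite{R} for $j=0$; Glass and Guerrero \cite{GG}, sharpened in \cite{CRZ,Ng}, for $j=1$; Cerpa, Rivas and Zhang \cite{CRZ} for $j=2$). \emph{Let $f=y+y^2/2$. For $L$ outside a countable set of critical lengths, which depends on $j$, and for every $T>0$, any two sufficiently small states in $L^2(0,L)$ can be joined in time $T$ with an input $h\in\cU(0,T)$.}
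\medskip

Critical lengths were studied through power series expansions by Coron and Cr\'epeau \cite{CC}, Cerpa \cite{C}, and Cerpa and Cr\'epeau \cite{CeC}. Obstructions for small times and small inputs were found by Coron, Koenig and Nguyen \cite{CKN} and by Nguyen \cite{Ng}. A recent preprint, which disputes the main theorem of \cite{CC}, gives an obstruction for inputs of any size.

\medskip\noindent
{\bf Theorem B} (Zhuo and Liu \cite{ZL}). \emph{Let $f=y+y^2/2$, $j=0$ and $L\in2\pi\mathbb N^*$. No nonzero nonnegative state in $C_c^\infty(0,L)$ can be joined to $0$, in either direction, in any time.}
\medskip

The classical results for large states need more inputs, together with either a long time or an interior force.

\medskip\noindent
{\bf Theorem C} (\cite[Theorem 5.3]{CRZ}; Chapouly \cite{Ch}). \emph{With all three boundary inputs, any two states of the KdV equation in $L^2(0,L)$ can be joined in a time that depends on their size. The time can be taken arbitrarily short if a force depending only on $t$ is added to the equation as a fourth control.}
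\medskip

Three questions close the paper \cite{CRZ} (Open Problems 5.1--5.3 there). Is the nonlinear system controllable at critical lengths? Is it globally controllable? Can large states be joined in short time? We show that the three answers are positive, with a single input, for \emph{every} polynomial flux of degree at least three.

We work with strong solutions, for which the problem is locally well-posed whatever the degree. Spaces written without a domain refer to $x\in(0,L)$. Let
\[
Z=\{\va\in H^3:\ \va(0)=\va^{(j)}(L)=0\},
\]
and, for a compact time interval $I$,
\begin{gather*}
X(I)=C(I;L^2)\cap L^2(I;H^1),\qquad Y(I)=\{y\in C(I;H^3):\ y_t\in X(I)\},\\
\cT(I)=\{y\in Y(I):\ y(t)\in Z\text{ for all }t,\ (By)'\in\cU(I)\}.
\end{gather*}
A \emph{trajectory} is a real solution of \eqref{eq} in $\cT(I)$, and $h=By$ is its input. Trajectories with matching end states can be concatenated, since a piecewise $H^{1/3}$ function belongs to $H^{1/3}$.

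\begin{theo}\label{main}
Let $d\ge3$, $j\in\{0,1,2\}$, $L>0$ and $T>0$. For any $y_0,y_T\in Z$ there is an input $h\in H^1(0,T)$ such that the solution of \eqref{eq}, \eqref{bc} with $y|_{t=0}=y_0$ exists on $[0,T]$, is unique in $Y([0,T])$, and satisfies $y|_{t=T}=y_T$.
\end{theo}

From degree four on, the same scalar input controls the whole motion.

\begin{theo}\label{track}
Let $d\ge4$ and $1\le p<d$. For any real $\bar y\in L^p((0,L)\times(0,T))$ and any $\eps>0$, the input in Theorem \ref{main} can be chosen so that, in addition,
\[
\|y-\bar y\|_{L^p((0,L)\times(0,T))}\le\eps .
\]
\end{theo}

\begin{rem}
Theorem \ref{main} applies to $f=y+y^2/2+\delta y^d$ for all $\delta\ne0$ and $d\ge3$. It does not cover the KdV equation itself, and its statement is false for $d=2$; see Theorem B or, independently, Proposition \ref{obst}. Theorem \ref{track} is false for $p=d$, because an $L^d$ limit of solutions of \eqref{eq} is a weak solution.
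\end{rem}

Linearization at the origin says nothing about large states, so a different tool is needed. A wave $w$ of large wave number $k$ travels to the left with speed $3k^2$. It crosses the interval before the nonlinearity can deform it. On its way it changes the flux felt by the slow part $u$ of the solution from $f(u)$ to the time average of $f(u+w)$. For $d\ge4$ we show that resonances among the waves give the average of $w^d$ an essentially arbitrary profile in $x$. The boundary input then imitates a force acting on the whole interval. For $d=3$ the waves produce instead a drift of arbitrary strength, which carries the old state out and the new one in. In both cases we get approximate controllability, and a Fredholm and fixed point argument makes it exact.

Several of the ideas have antecedents. Generating new control directions by fast oscillations, and deducing exact statements in finite dimension from uniform approximate controllability by a topological argument, go back to Agrachev and Sarychev \cite{AS} and Shirikyan \cite{Sh}, for interior controls. The use of a strong drift comes from Coron's return method \cite{Co}, as in \cite{Ch}. The Wiener algebra was used in nonlinear geometric optics by Joly, M\'etivier and Rauch \cite{JMR}. Concentrating oscillations on small sets of times is a device from convex integration \cite{CL}; see \cite{GMPR} for convex integration applied to weak solutions of periodic generalized KdV equations.

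Section \ref{s2} contains the linear estimates. Section \ref{s3} proves three control results for linear equations. Theorems \ref{main} and \ref{track} are proved in Section \ref{s4}. Section \ref{s5} discusses the quadratic case and lists some questions. Three technical lemmas are proved in the appendices.

\section{Linear estimates}\label{s2}

We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the $L^2$ and supremum norms in $x$. If $v(0)=0$, then
\begin{equation}\label{agmon}
\|v\|_\infty^2\le2\|v\|\,\|v_x\|\le 2L\|v_x\|^2 .
\end{equation}
Similarly, $X(I)\subset L^4(I;L^\infty)$.

\subsection{The forward linear system}

Let $b\in\R$ and $I=[t_0,t_1]$. Consider
\begin{equation}\label{lin}
y_t+by_x+y_{xxx}=G,\qquad y|_{t=t_0}=y_0,
\end{equation}
with the conditions \eqref{D} or \eqref{N}. Let $\mathbf g$ denote the pair $(g_2,g_3)$ or $(h_2,h_3)$. Put $\mathcal G=H^{1/3}(I)\times L^2(I)$ in the first case and $\mathcal G=L^2(I)\times L^2(I)$ in the second. We call $(y_0,\mathbf g)$ \emph{admissible} if $y_0\in H^3$, $\mathbf g'\in\mathcal G$, and $y_0$ satisfies the three boundary conditions at $t=t_0$.

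\begin{prop}\label{wp}
{\rm(i)} For $y_0\in L^2$, $\mathbf g\in\mathcal G$ and $G\in L^1(I;L^2)$ there is a unique solution in $X(I)$.

{\rm(ii)} For admissible $(y_0,\mathbf g)$ and $G\in W^{1,1}(I;L^2)$ the solution lies in $Y(I)$, and $y_t$ is the solution with data $G(t_0)-by_0'-y_0'''$, $\mathbf g'$, $G_t$.

In both cases the solution is a bounded linear function of the data.
\end{prop}

For $b=1$, part (i) is contained in \cite[Propositions 2.1 and 2.3]{CRZ}; see \cite{BSZ,KRZ}. Other values of $b$ follow by iteration on short intervals, since $\|y_x\|_{L^1(I;L^2)}\le|I|^{1/2}\|y\|_{X(I)}$. For (ii), solve for $y_t$ by (i), integrate in time, and recover $y_{xxx}$ from the equation.

All our energy estimates come from the next lemma.

\begin{lemm}\label{energy}
Let $v\in X(I)$ be a real solution of $v_t+v_{xxx}+F_x=G$, with $F\in L^2(I;H^1)$ and $G\in L^1(I;L^2)$. Assume that $v(0,t)=v_x(L,t)=0$, and that either $v_{xx}(L,\cdot)=\beta\in L^2(I)$, or $v(L,t)=0$, in which case we put $\beta=0$. Suppose that
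\[
|F|\le m(t)|v|+n(t)(1+|\ell|),\qquad m,n\in L^2(I),\quad \ell\in X(I).
\]
Then $e(t)=\int_0^L(1+x)v^2dx$ satisfies, in the sense of distributions and with $C=C(L)$,
\begin{equation}\label{en}
e'+2\|v_x\|^2\le C(m^2+\|\ell\|_\infty^4)\,e+C(1+\|\ell\|^2)\,n^2+C\beta^2+C\|G\|\sqrt e .
\end{equation}
If $v(L,t)=0$, an extra term $c(t)v_x$ in the equation only adds $|c|e$ to the right-hand side.
\end{lemm}

\begin{proof}
Multiply by $2(1+x)v$ and integrate by parts, which is justified by approximation with the solutions of Proposition \ref{wp}(ii). The boundary term at $x=0$ is $v_x(0,t)^2\ge0$, so
\[
e'+3\|v_x\|^2\le C\|F\|\,\|v_x\|+C(|F(L)|+|\beta|)\,|v(L)|+C\|G\|\sqrt e .
\]
Now use $n|\ell(L)v(L)|\le n^2+\|\ell\|_\infty^2v(L)^2$, \eqref{agmon} and Young's inequality. The last claim follows from $-2\int(1+x)vv_x\,dx=\|v\|^2$.
\end{proof}

\subsection{Estimates in the Wiener algebra}

Boundary layers will produce fluxes whose value at $x=L$ differs from their limit from the left. Let $\one$ be the indicator function of the point $L$, and let
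\[
E=C([0,L];\mathbb C)\oplus\mathbb C\one .
\]
This is a Banach algebra under the supremum norm. It is dense in the Hilbert space $H=L^2([0,L],dx+\delta_L)$. Put
\[
|F|_*=\|F\|_{L^1}\quad(j=0,1),\qquad |F|_*=\|F\|_{L^1}+|F(L)|\quad(j=2).
\]
We write $F_n\rightharpoonup F$ if $F_n$ is bounded in $E$ and converges to $F$ weakly in $H$.

For $G\in L^1$, let $\rho=R(s)G$ solve
\[
s\rho+\rho'''=G,\qquad \rho(0)=\rho'(L)=0,\qquad \rho(L)=0\ \ (j=0,1),\quad \rho''(L)=0\ \ (j=2).
\]
For $F\in E$, let $\rho=K(s)F$ solve $s\rho+(\rho''+F)'=0$ in $(0,L)$ under the same conditions, except that for $j=2$ the last one becomes $\rho''(L)=F(L)-F(L-)$. Thus $K(s)F=-R(s)F'$ for $F\in H^1$. In particular $K(s)1=0$.

\begin{lemm}\label{res}
There are $\gamma_0,C>0$ such that, for $\operatorname{Re}s\ge\gamma_0$, the operators $R(s)$ and $K(s)$ are well defined, are holomorphic in $s$, and satisfy
\[
\|R(s)G\|_\infty\le C|s|^{-2/3}\|G\|_{L^1},\qquad
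\|K(s)\one\|_\infty\le C|s|^{-2/3},\qquad
\|K(s)F\|_\infty\le C|s|^{-1/3}|F|_* .
\]
If $F_n\rightharpoonup0$, then $\|K(s)F_n\|_\infty\to0$ for each $s$.
\end{lemm}

The proof is in the appendices. Note that $K(s)$ extends to $H$.

Fix $T>0$ and $\theta\in C_c^\infty(-1,T+1)$ with $\theta=1$ on $[0,T]$. For square integrable functions of $t$ supported in $[0,T+1]$, define
\[
\cR G=\theta\,\mathcal L^{-1}[R(s)\hat G(s)],\qquad \cK F=\theta\,\mathcal L^{-1}[K(s)\hat F(s)],
\]
where $\hat F=\mathcal LF$ is the Laplace transform in $t$. By the Paley--Wiener theorem these operators are causal: the output on $[0,T']$ depends only on the input on $[0,T']$.

Let $\A$ be the Banach algebra of functions
\[
F(t)=F_\infty+\int_\R e^{i\omega t}\tilde F(\omega)\,d\omega,\qquad F_\infty\in E,\quad\tilde F\in L^1(\R;E),
\]
with norm $\|F\|_\A=\|F_\infty\|_E+\|\tilde F\|_{L^1(\R;E)}$. This norm dominates the supremum in $(x,t)$, and $H^1(\R;H^1)$ embeds in $\A$. Let $\A_0$ be the closed ideal of functions supported in $[0,T+1]$. Multiplication by $e^{i\nu t}$, $\nu\in\R$, is an isometry of $\A_0$. The norms $\|F\|_\gamma=\|e^{-\gamma t}F\|_\A$ are all equivalent on $\A_0$, and $\|PF\|_\gamma\le\|P\|_\A\|F\|_\gamma$.

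\begin{prop}\label{wiener}
\begin{enumerate}
\item[\rm(i)] For $\gamma>\gamma_0$ and $F\in\A_0$ we have $\|\cK F\|_\gamma\le C\gamma^{-1/3}\|F\|_\gamma$, with $C$ independent of $\gamma$. The same bound holds for the norm $\|e^{-\gamma t}F\|_{L^2(0,T';H)}$, $T'\le T$.
\item[\rm(ii)] For $G\in L^2(0,T;L^2)$, $\beta\in L^2(0,T)$, $a\in\A_0$ and $F\in E$,
\[
\|\cR G\|_\A\le C\|G\|_{L^2(0,T;L^2)},\quad \|\cK(\beta\one)\|_\A\le C\|\beta\|_{L^2(0,T)},\quad \|\cK(aF)\|_\A\le C\|a\|_\A|F|_* .
\]
\item[\rm(iii)] Let $F_n$ be bounded in $E$ and $\nu_n\in\R$. If $|\nu_n|\to\infty$, then $\cK(ae^{i\nu_nt}F_n)\to0$ and $\cR(ae^{i\nu_nt}F_n)\to0$. If $F_n\rightharpoonup0$, then $\cK(aF_n)\to0$. These limits hold in $\A_0$, uniformly for $a$ in compact subsets of $\A_0$.
\item[\rm(iv)] Let $T'\le T$ and $r\in C([0,T'];H^3)\cap H^1(0,T';L^2)$. Suppose that $r|_{t=0}=0$, that $r(0,t)=r_x(L,t)=0$, and that $r(L,t)=0$ if $j\ne2$. Then on $[0,T']$
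\[
r=\cR(r_t+r_{xxx})+\cK(r_{xx}(L,\cdot)\one).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The Fourier transform of $e^{-\gamma t}F$ is $\hat F(\gamma+i\omega)$. So (i) follows from Lemma \ref{res}, using Plancherel's theorem and causality for the second norm. Now fix $\gamma$. The first two bounds in (ii) follow from the Cauchy--Schwarz inequality, since $|\gamma+i\omega|^{-2/3}\in L^2(\R)$. The third is immediate. For (iii),
\[
\|\cK(ae^{i\nu_nt}F_n)\|_\gamma\le C\int_\R\big\|K(\gamma+i\omega+i\nu_n)[\hat a(\gamma+i\omega)F_n]\big\|_\infty\,d\omega .
\]
The integrand is at most $C\|\hat a(\gamma+i\omega)\|_E$. It tends to zero pointwise if $|\nu_n|\to\infty$, or if $\nu_n=0$ and $F_n\rightharpoonup0$. The operator $\cR$ is treated in the same way. The convergence is uniform on compact sets because these linear maps of $a$ are uniformly bounded. For (iv), extend $r$ beyond $T'$ by $r(T')$ times a cutoff, take the Laplace transform, and use causality.
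\end{proof}

\section{Linear control systems}\label{s3}

\subsection{Exact controllability in $Z$}

We are free to choose the first order term of the linear part, and so to avoid the critical lengths.

\begin{prop}\label{linctrl}
There is $b>0$ such that the following holds for every $I=[t_0,t_1]$. There is a bounded linear map that sends $\zeta\in Z$ to a solution $v\in\cT(I)$ of $v_t+bv_x+v_{xxx}=0$ with $v(t_1)=\zeta$. Moreover, the final values of the solutions in $\cT(I)$ with $v(t_0)=0$ form a subspace of finite codimension in $Z$.
\end{prop}

\begin{proof}
For $b=1$ and a non-critical length, the linear system with conditions \eqref{bc} is exactly controllable in $L^2$, in any time, with inputs in $\cU(I)$. This is \cite{R} for $j=0$ and \cite[Proposition 3.1]{CRZ} for $j=2$. For $j=1$, \cite[Theorem 1.4]{Ng} steers the KdV equation from $0$ to $\eps\va$, for $\va\in L^2$ and small $\eps$, with an input of size $O(\eps)$ in $H^{1/3}$. Dividing by $\eps$ and taking a weak limit gives the linear statement. The change of variables $(x,t)\mapsto(b^{1/2}x,b^{3/2}t)$ extends the result to any $b>0$ for which $b^{1/2}L$ is not critical. Fix such a $b$.

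Given $\zeta$, choose $\mu\in\cU(I)$, linearly and boundedly in $\zeta$, that steers $0$ to $-\zeta'''-b\zeta'$. Let $v_0\in\cT(I)$ be the solution with zero initial value and input $\int_{t_0}^t\mu$. By Proposition \ref{wp}(ii), $\partial_tv_0(t_1)=-\zeta'''-b\zeta'$. Hence $\zeta-v_0(t_1)$ belongs to the finite-dimensional space $\{\va\in Z:\va'''+b\va'=0\}$. This proves the second claim, and $v=v_0+\zeta-v_0(t_1)$ proves the first.
\end{proof}

\subsection{Wave trains and their stresses}

For large $k>0$ let
\[
\va_k(x)=e^{ik(x-L)}+p_ke^{-k(\sqrt3+i)x/2}+q_ke^{k(\sqrt3-i)(x-L)/2},
\]
where $p_k,q_k$ are determined by $\va_k(0)=\va_k^{(j)}(L)=0$. Then $e^{ik^3t}\va_k$ solves $w_t+w_{xxx}=0$. As $k\to\infty$, we have $p_k=-e^{-ikL}+o(1)$ and $q_k=-e^{2\pi ij/3}+o(1)$. Therefore $\va_k$ is uniformly bounded, and
\begin{equation}\label{phik}
\va_k(x)-e^{ik(x-L)}\to0\quad(0<x<L),\qquad \va_k(L)\to\varpi:=1-e^{2\pi ij/3}.
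\end{equation}
For $j=2$ we have $|\varpi|=\sqrt3$.

A \emph{wave train} is a sequence of real functions
\[
W_n=\sum_l\big(a_le^{ik_{l,n}^3t}\va_{k_{l,n}}+\text{complex conjugate}\big),
\]
with a fixed finite set of indices $l$, fixed $a_l\in\mathbb C$, and $k_{l,n}\to+\infty$. We require that for each integer vector $(m_l)$ one of the following holds:
\begin{itemize}
\item $|\sum m_lk_{l,n}^3|\to\infty$;
\item $\sum m_lk_{l,n}^3=0$ for all $n$, and $\sum m_lk_{l,n}$ has a limit $\kappa\in[-\infty,\infty]$.
\end{itemize}
Expand a power $W_n^q$ into monomials in the $a_l$ and $\bar a_l$. Terms of the first kind have the form $e^{i\nu_nt}F_n$, with $|\nu_n|\to\infty$ and $F_n$ bounded in $E$. Terms of the second kind do not depend on $t$. By \eqref{phik}, the product of the factors $\va_k$, $\bar\va_k$ in such a term converges in the sense of $\rightharpoonup$. On $[0,L)$ the limit is $e^{i\kappa(x-L)}$, or $0$ if $\kappa$ is infinite. At $L$ it is $\varpi^{q_+}\bar\varpi^{q_-}$, where $q_+$ and $q_-$ count the unconjugated and conjugated factors.

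Let $M_q\in E$ be the sum of the limits of all terms of the second kind. It is real. We call $M_d$ the \emph{stress} of the wave train. Let $\cC$ be the closure for $|\cdot|_*$, among the real elements of $E$, of the convex cone generated by all stresses and the constants $\pm1$.

\begin{prop}\label{cone}
If $d\ge4$, then $\cC$ contains every real element of $E$. If $d=3$, then $\pm\one\in\cC$.
\end{prop}

\begin{proof}
If $j\ne2$, the value at $L$ plays no role, since $|\one|_*=0$.

\emph{The case $d=3$, $j=2$.} Take $k_{1,n}=n$ and $k_{2,n}=2^{1/3}n$. The only cubic terms independent of $t$ are $a_1^2\bar a_2$ and its conjugate, and for them $\kappa$ is infinite. So $M_3=6|\varpi|^2\operatorname{Re}(a_1^2\bar a_2\varpi)\one$, which can have either sign.

\emph{The case of odd $d\ge5$.} We use the five-wave resonance
\[
1+5+9=7+8,\qquad 1^3+5^3+9^3=7^3+8^3 .
\]
Given $\kappa\in\R$, put $(N_l)=(1,5,9,7,8)$, $(\kappa_l)=\frac{\kappa}{24}(25,-1,0,0,0)$ and
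\[
k_{l,n}^3=N_l^3n^3+3N_l^2\kappa_ln^2,\qquad\text{so that}\quad k_{l,n}=N_ln+\kappa_l+O(1/n).
\]
This defines a wave train. For $m=(1,1,1,-1,-1)$ we have $\sum m_lk_{l,n}^3=0$ and $\sum m_lk_{l,n}\to\kappa$. The stress is a polynomial in $(a,\bar a)$. Its coefficient of $a_1a_2a_3\bar a_4\bar a_5|a_1|^{d-5}$ is a positive multiple of the function equal to $e^{i\kappa(x-L)}$ on $[0,L)$ and to $\varpi|\varpi|^{d-1}$ at $L$.

Since $d$ is odd, $\cC$ is a linear space. A functional continuous for $|\cdot|_*$ has the form $F\mapsto\int\psi F\,dx+\psi_LF(L)$ with $\psi\in L^\infty$. If it vanishes on $\cC$, it vanishes on each coefficient of the stress. Thus
\[
\int_0^L\psi(x)e^{i\kappa(x-L)}dx=-\psi_L\varpi|\varpi|^{d-1}\qquad\text{for all }\kappa\in\R .
\]
By the Riemann--Lebesgue lemma both sides vanish. Hence $\psi=0$. Also $\psi_L=0$, because $\varpi\neq0$ if $j=2$, and by continuity for $|\cdot|_*$ otherwise. The Hahn--Banach theorem gives the claim.

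\emph{The case of even $d\ge4$.} Here we focus the waves at an interior point. For $\varrho>0$ and finitely many integers $l$, take
\[
k_{l,n}^3=n^6+3l\varrho n^5,\qquad\text{so that}\quad k_{l,n}=n^2+l\varrho n-l^2\varrho^2+O(1/n).
\]
A term is independent of $t$ exactly when $\sum m_l=\sum lm_l=0$, and then $\kappa=-\varrho^2\sum l^2m_l$. So this is a wave train, and for $x<L$
\begin{equation}\label{even}
M_d(x)=\binom d{d/2}\frac{\varrho}{2\pi}\int_0^{2\pi/\varrho}|\Psi(x,\tau)|^dd\tau,\qquad \Psi=\sum_la_le^{il\varrho\tau-il^2\varrho^2(x-L)},
\end{equation}
while $M_d(L)=|\varpi|^dM_d(L-)$. By truncating Fourier series, we see that the function so defined lies in $\cC$ for every smooth solution of $\Psi_x=i\Psi_{\tau\tau}$ with period $2\pi/\varrho$ in $\tau$.

Apply this to the periodization in $\tau$ of the Gaussian solution
\[
\zeta^{-1/2}e^{-\tau^2/(4\zeta)},\qquad\zeta=\eps+i(x-x_0).
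\]
As $\varrho\to0$, the integral in \eqref{even} converges, uniformly in $x\in[0,L]$, to
\[
\int_\R|\zeta|^{-d/2}e^{-d\eps\tau^2/(4|\zeta|^2)}d\tau=C_\eps\,g_\eps(x-x_0),\qquad g_\eps(x)=(\eps^2+x^2)^{-(d-2)/4}.
\]
Hence $\cC$ contains $g_\eps(\cdot-x_0)$, with its value at $L$ multiplied by $|\varpi|^d$. Because $d\ge4$, the integral $J_\eps=\int_{-L}^Lg_\eps$ tends to infinity as $\eps\to0$, whereas $g_\eps$ stays bounded outside any neighborhood of the origin. So $g_\eps/J_\eps$ is an approximate identity. Integrating in $x_0$, we find that $\cC$ contains every nonnegative function in $C_c(0,L)$.

If $j=2$, the choice $\Psi=1$ gives $1+(3^{d/2}-1)\one\in\cC$, and therefore $\one\in\cC$. It follows that $\cC$ contains all nonnegative elements of $E$. Since $-1\in\cC$, the proof is finished.
\end{proof}

\subsection{Control by a strong drift}

The next result is needed only when $d=3$.

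\begin{prop}\label{drift}
Let $\varsigma=\pm1$, $y_0\in Z$ and $\eps>0$, and let $\Sigma\subset Z$ be compact. There is a constant $C_\eps$ such that, for some arbitrarily small $\tau>0$, one can find
\begin{itemize}
\item a function $c=\varsigma\alpha^2$ with $\alpha\in C_c^\infty(0,\tau)$ and $\int|c|\,dt=2L$,
\item real functions $V=V^z\in C^\infty([0,\tau];H^3)$, depending continuously on $z\in\Sigma$,
\end{itemize}
such that $V(0,t)=0$, $V(t)\in Z$ if $j\ne2$, and
\[
V|_{t=0}=y_0,\qquad V|_{t=\tau}=z,\qquad|V|\le C_\eps,\qquad\int_0^\tau\|V_t+V_{xxx}+cV_x\|\,dt\le\eps .
\]
\end{prop}

\begin{proof}
Apply one fixed cutoff and mollification to $y_0$ and to all $z\in\Sigma$. This gives smooth functions $\psi_0$ and $\psi_1$, supported in some $[\eta,L-\eta]$, with $\|y_0-\psi_0\|\le\eps/3$ and $\|z-\psi_1\|\le\eps/3$. Choose $S>0$ and $\alpha_*\in C_c^\infty(0,S)$ with $\int\alpha_*^2=2L$, such that $\alpha_*(s)=1$ whenever $\eta\le\int_0^s\alpha_*^2\le2L-\eta$. For large $k$ put
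\[
\tau=S/k^2,\qquad\alpha(t)=k\alpha_*(k^2t),\qquad\sigma(t)=\int_0^t\alpha^2 .
\]
Then $c=\varsigma k^2$ whenever $\eta\le\sigma\le2L-\eta$. The function
\[
V_0=\psi_0(x-\varsigma\sigma)+\psi_1(x-\varsigma\sigma+2\varsigma L)
\]
satisfies $(\partial_t+c\partial_x)V_0=0$ and goes from $\psi_0$ to $\psi_1$ on $[0,L]$. Let $j'=1$ if $j=1$ and $j'=0$ otherwise. We add a corrector $V_1$ so that $V_0+V_1$ vanishes at $0$ and $\partial_x^{j'}(V_0+V_1)$ vanishes at $L$.

If $\varsigma=-1$, take $V_1=A_1(\sigma)e^{-kx}+A_2(\sigma)e^{k(x-L)}$. The two conditions determine $A_1$ and $A_2$. These are bounded in $C^1$ uniformly in $k$, and vanish for $\sigma\notin[\eta,2L-\eta]$. Since $\partial_x^3-k^2\partial_x$ annihilates $e^{\pm kx}$, we get $\|(\partial_t+\partial_x^3+c\partial_x)V_1\|=O(k^{3/2})$.

If $\varsigma=1$, take $V_1=A_1(x+2\sigma)\cos kx+A_2(x+2\sigma)\sin kx$, where $A_1(\xi)=-\psi_1(2L-\xi/2)$ and
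\begin{align*}
A_2(\xi)&=-\psi_0\big(\tfrac{3L-\xi}2\big), & kL&\in\tfrac\pi2+2\pi\mathbb N, &&\text{if }j'=0,\\
A_2(\xi)&=-k^{-1}\big[\psi_0'\big(\tfrac{3L-\xi}2\big)+A_1'(\xi)\big], & kL&\in2\pi\mathbb N, &&\text{if }j'=1.
\end{align*}
The two conditions hold by substitution. Both profiles are supported in $[L+2\eta,4L-2\eta]$, so again $V_1=0$ on $[0,L]$ for $\sigma\notin[\eta,2L-\eta]$. When $c=k^2$,
\[
(\partial_t+\partial_x^3+c\partial_x)\big[A(x+2\sigma)e^{ikx}\big]=(3ikA''+A''')e^{ikx}=O(k).
\]

In both cases the residual of $V_0+V_1$ is $O(k^{-1/2})$ in $L^1(0,\tau;L^2)$. Finally set
\[
V=V_0+V_1+\vartheta_0(k^2t)(y_0-\psi_0)+\vartheta_1(k^2t)(z-\psi_1).
\]
Here $\vartheta_0$ decreases from $1$ to $0$ on $[0,S]$, $\vartheta_1$ increases from $0$ to $1$, and both are smooth and vanish on the support of $\alpha_*$. The last two terms add at most $2\eps/3+O(\tau)$ to the residual. It remains to take $k$ large.
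\end{proof}

\section{Nonlinear control systems}\label{s4}

Throughout this section $d\ge3$. We need two facts about strong solutions, both proved in the appendices.

\begin{lemm}\label{lwp}
Let $c\in C^\infty(I)$, and consider $y_t+y_{xxx}+c(t)y_x+f(y)_x=0$ with \eqref{D} or \eqref{N} and admissible data. There is a unique maximal solution of class $Y$, and its life span is bounded below in terms of the norms of the data. If its norm in $L^{2d-2}_tL^\infty_x$ stays bounded, it exists on all of $I$. The data for which it exists on $I$ form an open set, on which the solution is a $C^1$ function of the data with values in $Y(I)$.
\end{lemm}

\begin{lemm}\label{smooth}
Let $u$ and $y$ be trajectories on $I=[t_0,t_1]$ with the same input, and suppose that
\[
\delta:=\|y-u\|_{L^\infty(I;L^2)}+\|y-u\|_{L^{2d-2}(I;L^\infty)}\le1 .
\]
Then $\|y(t_1)-u(t_1)\|_{H^3}\le C\delta$, where $C$ depends only on $f$, $L$, $|I|$ and a bound for $\|u\|_{Y(I)}$.
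\end{lemm}

The main theorems follow from the next two propositions.

\begin{prop}\label{approx}
Let $y_0\in Z$ and $T,\eta>0$, and let $\Sigma\subset Z$ be compact. There are $T'\in(0,T]$ and trajectories $y^z$ on $[0,T']$, continuous in $z\in\Sigma$, such that
\[
y^z|_{t=0}=y_0,\qquad\|y^z(T')-z\|_{H^3}\le\eta .
\]
If $d\ge4$, $1\le p<d$ and $\bar y\in C_c^\infty((0,L)\times(0,T))$ is real, one can take $T'=T$ and have also $\|y^z-\bar y\|_{L^p((0,L)\times(0,T))}\le\eta$.
\end{prop}

\begin{prop}\label{exact}
For $y_T\in Z$ there are $M,\tau_0>0$ such that each $\tau\in(0,\tau_0]$ admits a compact set $\Sigma\subset Z$ and $\eta>0$ with the following property. If $\Phi:\Sigma\to Z$ is continuous and $\|\Phi(z)-z\|_{H^3}\le\eta$ on $\Sigma$, then for some $z\in\Sigma$ a trajectory with $|y|\le M$ joins $\Phi(z)$ to $y_T$ in time $\tau$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{track}]
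Take $\tau<T$, $\Sigma$ and $\eta$ from Proposition \ref{exact}. Apply Proposition \ref{approx} with $T-\tau$ in place of $T$, and put $\Phi(z)=y^z(T')$. By concatenation, any state of $Z$ can be joined to any other in some time not exceeding $T$, and $T$ is arbitrary. To use exactly the time $T$, go from $y_0$ to $0$ in time at most $T/2$, rest at $0$, and go from $0$ to $y_T$ in time at most $T/2$. Uniqueness is part of Lemma \ref{lwp}.

For Theorem \ref{track} we may assume, by density, that $\bar y\in C_c^\infty((0,L)\times(0,T))$. Choose $\tau$ so small that $\bar y$ is supported in $t<T-\tau$ and $M(L\tau)^{1/p}\le\eps/2$. Decrease $\eta$ so that $\eta\le\eps/2$, and use the second part of Proposition \ref{approx}.
\end{proof}

\subsection{The averaged system}

The proof of Proposition \ref{approx} rests on the fact that many paths which are not trajectories can be shadowed by trajectories. Let $\mathcal P$ be the Banach space of real functions $u\in C([0,T];H^3)\cap H^1(0,T;H^1)$ such that $u(0,t)=0$, $(Bu)'\in\cU(0,T)$, and $u(t)\in Z$ if $j\ne2$. For $j=2$ no condition is imposed on $u_{xx}(L,t)$.

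\begin{prop}\label{relax}
Let $0<T_1<T$, and let $z\mapsto u^z$ be continuous from a compact metric space $\Sigma$ to $\mathcal P$. Suppose that $u^z|_{t=0}=y_0\in Z$ and that $u^z$ is a trajectory on $[T_1,T]$. If $d=3$, suppose also that every $u=u^z$ solves
\begin{equation}\label{cubic}
u_t+u_{xxx}+f_3\alpha_0(t)^2u_x+f(u)_x=0
\end{equation}
for a fixed real $\alpha_0\in C_c^\infty(0,T_1)$. Then for each $\eps>0$ there are trajectories $y^z$ on $[0,T]$, starting from $y_0$ and continuous in $z$, of the form
\[
y^z=u^z+w^z+r^z,\qquad w^z=0\ \text{ for }t\ge T_1,\qquad|r^z|\le\eps,\qquad Br^z=0 .
\]
If $d\ge4$ and $1\le p<d$, one can also have $\|w^z\|_{L^p((0,L)\times(0,T))}\le\eps$.
\end{prop}

We first record a stability lemma.

\begin{lemm}\label{stab}
For each $M>0$ there are $\eps_M,C_M>0$ with the following property. If $P(r)=\sum_{q=1}^dP_qr^q$ with $\|P_q\|_\A\le M$, and $r_0\in\A_0$ with $\|r_0\|_\A\le\eps_M$, then the equation $r=\cK P(r)+r_0$ has a solution $r\in\A_0$ with $\|r\|_\A\le C_M\|r_0\|_\A$. It depends continuously on $(P,r_0)$.
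\end{lemm}

\begin{proof}
Fix $\gamma$ so that $C\gamma^{-1/3}(M+1)\le1/2$ in Proposition \ref{wiener}(i). On a small ball of $(\A_0,\|\cdot\|_\gamma)$, whose radius depends only on $M$, the map $P$ has Lipschitz constant at most $M+1$. Apply the contraction mapping principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relax}]
We often omit $z$, and we extend $u$ to $H^1(\R;H^1)\subset\A$ by a bounded linear operator. Put $\alpha_0=0$ if $d\ge4$. Let $W^0_n$ be a wave train with a single wave, normalized so that $M^0_2=1/3$ on $[0,L)$. It has $M_1^0=M_3^0=0$. Set
\[
\tilde f(v)=f(v)+\tfrac12\alpha_0^2M_2^0f''(v),\qquad G=u_t+u_{xxx}+\partial_x\tilde f(u)\quad(0<x<L).
\]
Let $\beta=\tilde f(u)(L)-\tilde f(u)(L-)-u_{xx}(L)$ if $j=2$, and $\beta=0$ otherwise. The functions $G$ and $\beta$ are square integrable on $(0,T)$ and vanish for $t>T_1$. If $d=3$, then $G=0$ by \eqref{cubic}. By Proposition \ref{wiener}(ii), the defect
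\[
D^z=\cR G-\cK(\beta\one)
\]
is a continuous function of $z$ with values in $\A_0$. We shall construct $w$ and a small solution $r\in\A_0$ of
\begin{equation}\label{req}
r=\cK\big[f(u+w+r)-\tilde f(u)\big]-D-\cR(w_t+w_{xxx}).
\end{equation}
We may assume that $\eps$ is small, and it suffices to obtain $|r|\le C\eps$ with $C$ independent of $\eps$.

\emph{Step 1: decomposition of the defect.} Consider the closed convex cone in $\A_0$ generated by the functions $f_d\cK(\alpha^dM_d)$, where $M_d$ is a stress and $0\le\alpha\in C_c^\infty(0,T_1)$. By Proposition \ref{wiener}(ii) and $K(s)1=0$, it contains $f_d\cK(\alpha^dF)$ for all $F\in\cC$. By Proposition \ref{cone} it therefore contains $\pm\cK(\alpha^d\one)$ and, if $d\ge4$, also $\pm\cR(\alpha^dF')$ for all real $F\in H^1$. The functions $\alpha^d$ span a dense subspace of $L^2(0,T_1)$, so the cone contains each $D^z$.

A partition of unity on $\Sigma$ now gives wave trains $W^1_n,\dots,W_n^m$ and functions $\alpha_i^z=\lambda_i(z)^{1/d}\alpha_i$, with $\lambda_i\ge0$ continuous and $\alpha_i\in C_c^\infty(0,T_1)$, such that
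\begin{equation}\label{dec}
\Big\|D^z-f_d\sum_{i=1}^m\cK\big((\alpha_i^z)^dM_d^i\big)\Big\|_\A\le\eps\qquad(z\in\Sigma).
\end{equation}
Put also $\alpha_0^z=\alpha_0$.

\emph{Step 2: the averaged equation.} Let $\langle\cdot\rangle$ denote the mean of a periodic function. Choose smooth nonnegative $1$-periodic functions $\chi_0,\dots,\chi_m$ with disjoint supports, each of measure at most $\vartheta$ per period, such that $\langle\chi_0^2\rangle=1$ and $\langle\chi_i^d\rangle=1$ for $i\ge1$. H\"older's inequality gives
\begin{equation}\label{int}
\langle\chi_i^q\rangle\le\vartheta^{1-q/d}\qquad(i\ge1,\ 1\le q<d).
\end{equation}
Define the averaged flux
\[
\bar f(v)=f(v)+\sum_{q=1}^d\frac{f^{(q)}(v)}{q!}\sum_{i=0}^m\langle\chi_i^q\rangle(\alpha_i^z)^qM_q^i .
\]
By \eqref{int},
\[
\bar f(v)=\tilde f(v)+f_d\sum_{i=1}^m(\alpha_i^z)^dM_d^i+Q(v),
\]
where the coefficients of the polynomial $Q$ tend to zero in $\A_0$ as $\vartheta\to0$, uniformly in $z$. The middle term does not depend on $v$. So, for small $\vartheta$, the coefficients of $r\mapsto\bar f(u+r)-\bar f(u)$ are bounded in $\A$ by a constant that depends on the family $u^z$ and on $\alpha_0$, but not on $\eps$. Moreover $\|\cK[\bar f(u)-\tilde f(u)]-D\|_\A\le2\eps$ by \eqref{dec}. Lemma \ref{stab} gives $r_1\in\A_0$, continuous in $z$, with
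\begin{equation}\label{r1}
r_1=\cK\big[\bar f(u+r_1)-\tilde f(u)\big]-D,\qquad\|r_1\|_\A\le C\eps .
\end{equation}

\emph{Step 3: the oscillations.} For $\Omega\ge1$ and large $n$ let
\[
w=\sum_{i=0}^m\chi_i(\Omega t)\,\alpha_i^z(t)\,W_n^i(x,t).
\]
This function is real, smooth, $Z$-valued and supported in $0<t<T_1$. If $d\ge4$, then $\alpha_0=0$, and \eqref{int} gives $\|w\|_{L^p}\le\eps$ for small $\vartheta$, uniformly in $z,\Omega,n$. We now fix $\vartheta$. The Fourier series of the $\chi_i$ converge absolutely, so $w$ is bounded in $\A_0$ uniformly in $z,\Omega,n$.

Put $v=u+r_1$, which ranges over a compact subset of $\A$. By \eqref{r1}, the function $r=r_1+r_2$ solves \eqref{req} if
\begin{equation}\label{r2}
r_2=\cK\big[f(v+w+r_2)-f(v+w)\big]+r_0,\qquad r_0=\cK\big[f(v+w)-\bar f(v)\big]-\cR(w_t+w_{xxx}).
\end{equation}
Since the $\chi_i$ have disjoint supports, Taylor's formula gives
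\[
f(v+w)-\bar f(v)=\sum_{q=1}^d\sum_{i=0}^m\frac{f^{(q)}(v)}{q!}(\alpha_i^z)^q\Big\{\big[\chi_i^q(\Omega t)-\langle\chi_i^q\rangle\big]M_q^i+\chi_i^q(\Omega t)\big[(W_n^i)^q-M_q^i\big]\Big\}.
\]
We also have $w_t+w_{xxx}=\sum_i\partial_t[\chi_i(\Omega t)\alpha_i^z]\,W_n^i$. Now apply Proposition \ref{wiener}(iii). The first term in braces does not depend on $n$, and it is an absolutely convergent series with nonzero frequencies in $2\pi\Omega\mathbb Z$. Its contribution to $r_0$ therefore tends to zero as $\Omega\to\infty$. For fixed $\Omega$, the contribution of the second term tends to zero as $n\to\infty$, by the definition of $M_q^i$. So does $\cR(w_t+w_{xxx})$. All these limits are uniform in $z$.

The coefficients of the polynomial in \eqref{r2} are bounded in $\A$ independently of $z,\Omega,n$. Choosing first $\Omega$ and then $n$ large, we obtain from Lemma \ref{stab} a solution with $\|r_2\|_\A\le\eps$.

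\emph{Step 4: identification with a trajectory.} Let $y$ be the maximal solution of \eqref{eq}, \eqref{bc} with initial value $y_0$ and input $h^z=B(u^z+w^z)$. These data are admissible and continuous in $z$. Suppose that $y$ exists on $[0,T']$, and put $\tilde r=y-u-w$. Then $\tilde r$ satisfies the hypotheses of Proposition \ref{wiener}(iv), and
\[
\tilde r_t+\tilde r_{xxx}=-\partial_x\big[f(y)-\tilde f(u)\big]-G-(w_t+w_{xxx})\qquad(0<x<L).
\]
If $j=2$, we also have $\tilde r_{xx}(L,t)=-u_{xx}(L,t)$. Since $\cR F_x=-\cK F$ for $H^1$-valued $F$, the definition of $\beta$ shows that $\tilde r$ solves \eqref{req} on $[0,T']$.

Hence $r-\tilde r=\cK[a(r-\tilde r)]$ on $[0,T']$ with a bounded function $a$. The $L^2$ bound in Proposition \ref{wiener}(i), with $\gamma$ large, gives $\tilde r=r$. Thus $y=u+w+r$ is bounded independently of $T'$. By Lemma \ref{lwp}, it exists on $[0,T]$ and depends continuously on $z$.
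\end{proof}

\subsection{Approximate controllability}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $\bar u^z$ be the trajectory that starts from $z$ with the constant input $Bz$. By Lemma \ref{lwp} and compactness, there is $\delta\in(0,T/3)$ such that $\bar u^z$ exists on $[0,\delta]$ and $\|\bar u^z(t)-z\|_{H^3}\le\eta/2$ there, for all $z\in\Sigma$. Fix a smooth function $\vartheta$ with $\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$.

\emph{The case $d\ge4$.} Let $T_1=T-\delta$, with $\delta$ so small that $\bar y$ is supported in $t<T_1$. Define
\[
u^z=\bar y+\vartheta\Big(\frac t\delta\Big)y_0+\vartheta\Big(\frac{T_1-t}\delta\Big)z\quad(t\le T_1),\qquad u^z=\bar u^z(t-T_1)\quad(t\ge T_1).
\]
Then $\|u^z-\bar y\|_{L^p}\le C\delta^{1/p}\le\eta/2$ for small $\delta$. Apply Proposition \ref{relax}. On $[T_1,T]$ the trajectories $y^z$ and $u^z$ have the same input and differ by at most $\eps$. Lemma \ref{smooth} gives $\|y^z(T)-\bar u^z(\delta)\|_{H^3}\le C\eps$, and it remains to take $\eps$ small.

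\emph{The case $d=3$.} Apply Proposition \ref{drift} with $\varsigma=\operatorname{sign}f_3$ and a small $\eps$. Write $c=f_3\alpha_0^2$, extended by zero for $t>\tau$. Below, $C$ is independent of $\eps$ and $\tau$, and $C_\eps$ is independent of $\tau$.

On $[0,\tau]$ let $u$ solve \eqref{cubic} with the same initial value and the same boundary values \eqref{D} as $V^z$. The difference $v=u-V^z$ satisfies
\[
v_t+v_{xxx}+cv_x+f(u)_x=G,\qquad\|G\|_{L^1(0,\tau;L^2)}\le\eps,\qquad|f(u)|\le C\|v\|_\infty^2|v|+C_\eps .
\]
Lemma \ref{energy} and \eqref{agmon} give
\[
e'+2\|v_x\|^2\le Ce^2\|v_x\|^2+|c|e+C_\eps+C\|G\|\sqrt e,\qquad e(0)=0 .
\]
Choose $\tau\le\delta$ with $C_\eps\tau\le\eps^2$. As long as $Ce^2\le1$, Gronwall's lemma and $\int|c|=2L$ give $\|v\|_X\le C\eps$. For small $\eps$ this bound persists by continuity. Since $X\subset L^4_tL^\infty_x$ and $2d-2=4$, Lemma \ref{lwp} shows that $u$ exists on $[0,\tau]$. We have $\|u(\tau)-z\|\le C\eps$, and $u(\tau)$ has the same boundary values \eqref{D} as $z$.

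Continue $u$ to $[\tau,\tau+\delta]$ as a solution of \eqref{eq}. If $j\ne2$, use \eqref{bc} with the constant input $Bz$. If $j=2$, use \eqref{N} with
\[
h_2=Bz,\qquad h_3(t)=u_{xx}(L,\tau)\,\vartheta\big((t-\tau)/\delta'\big),
\]
where $\delta'\le\delta/2$ is so small that $\|h_3\|_{L^2}\le\eps$ for all $z$. Now put $\bar u=\bar u^z(\cdot-\tau)$ and $v=u-\bar u$. Since $|f(u)-f(\bar u)|\le C(1+\|v\|_\infty^2)|v|$, Lemma \ref{energy} gives
\[
e'+2\|v_x\|^2\le Ce^2\|v_x\|^2+Ce+Ch_3^2,
\]
where the last term is absent if $j\ne2$. As before, $u$ exists up to $T'=\tau+\delta$, and $\|u-\bar u\|_{X([\tau,T'])}\le C\eps$.

The family $u^z$ so obtained is continuous in $z$ by Lemma \ref{lwp}. It satisfies the hypotheses of Proposition \ref{relax} on $[0,T']$, with $T_1=\tau+\delta/2$. On $[T_1,T']$ the resulting trajectory $y^z$ has the input $Bz$ and is within $C\eps$ of $\bar u$ in $L^\infty_tL^2_x\cap L^4_tL^\infty_x$. Lemma \ref{smooth} gives $\|y^z(T')-\bar u^z(\delta)\|_{H^3}\le C\eps$, which is at most $\eta/2$ for small $\eps$.
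\end{proof}

\subsection{From approximate to exact controllability}

We do not claim that the linearization along a large trajectory is controllable. It is enough that it misses only finitely many directions.

\begin{proof}[Proof of Proposition \ref{exact}]
Shift time so that the final time is $0$, and take $b$ from Proposition \ref{linctrl}.

\emph{Step 1: a trajectory that ends at $y_T$.} By Propositions \ref{wp}(ii) and \ref{linctrl}, there is a bounded linear map
\[
\Pi:Z\times W^{1,1}(-1,0;L^2)\to\cT([-1,0])
\]
such that $y=\Pi(\zeta,G)$ satisfies $y_t+by_x+y_{xxx}=G$ and $y|_{t=0}=\zeta$. For $y\in\cT([-1,0])$ with $y|_{t=0}=y_T$, let $G_y(t)$ be the value of $(by-f(y))_x$ at the time $\max(t,-\tau_0)$. Then $G_y(0)$ does not depend on $y$. On a ball of radius $R$, the map $y\mapsto\partial_tG_y\in L^1(-1,0;L^2)$ has bound and Lipschitz constant at most $C(R)\tau_0^{1/2}$. So $y\mapsto\Pi(y_T,G_y)$ is a contraction of this set, for $R$ large and then $\tau_0$ small. Its fixed point $y_*$ is a trajectory on $[-\tau_0,0]$ ending at $y_T$. Put $M=1+\sup|y_*|$.

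After decreasing $\tau_0$, the same argument applies to the linearized equation
\begin{equation}\label{linz}
v_t+bv_x+v_{xxx}+(av)_x=0,\qquad a=f'(y_*)-b .
\end{equation}
It shows that every $\zeta\in Z$ is the final value of a solution $v\in\cT([-\tau_0,0])$.

\emph{Step 2: finite codimension.} Let $I=[-\tau,0]$, $z_*=y_*(-\tau)$ and $\mu_*=(By_*)'$. Let $\Lambda(z,\mu)$ be the final value of the trajectory on $I$ with initial value $z$ and input $Bz+\int_{-\tau}^t\mu$. By Lemma \ref{lwp}, $\Lambda$ is $C^1$ on a neighborhood of $(z_*,\mu_*)$ in $Z\times\cU(I)$, and we may assume that the corresponding trajectories are bounded by $M$. All derivatives below are taken at $(z_*,\mu_*)$. By Step 1, $D\Lambda$ is onto $Z$.

We claim that $\partial_\mu\Lambda$ has closed range of finite codimension. We have $\partial_\mu\Lambda\,\mu=v|_{t=0}$, where $v$ solves \eqref{linz} with $v(-\tau)=0$ and $(Bv)'=\mu$. Write $v=v^0+v^1$, where $v^0$ solves the same problem with $a=0$. By Proposition \ref{linctrl}, the range of the bounded operator $\mu\mapsto v^0|_{t=0}$ has finite codimension, and is therefore closed. This property is stable under compact perturbations. So it suffices to show that $\mu\mapsto v^1|_{t=0}$ is compact.

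Let $\mu_n\to0$ weakly. Then $\partial_tv_n\to0$ weakly in $L^2(I;H^1)\cap H^1(I;H^{-2})$, and hence strongly in $L^2(I;C[0,L])$ by the Aubin--Lions lemma \cite{Si}. It follows that $v_n\to0$ uniformly and that $\partial_t(av_n)\to0$ in $L^2(I;L^\infty)$. The function $\partial_tv_n^1$ has zero initial and boundary data, so Lemma \ref{energy} gives $\partial_tv^1_n\to0$ in $X(I)$. Thus $v_n^1\to0$ in $C(I;H^1)$. The same holds for $v_n$, by interpolation with its $H^3$ bound. The equation for $v_n^1$ now gives $v_n^1|_{t=0}\to0$ in $H^3$, and the claim follows.

\emph{Step 3: the missing directions.} Let $\cN$ be a finite-dimensional complement of the range of $\partial_\mu\Lambda$, and let $\pi$ be the projection on $\cN$ along that range. The implicit function theorem gives a $C^1$ map $z\mapsto\mu(z)$ near $z_*$, with $\mu(z_*)=\mu_*$, such that
\[
\Delta(z):=\Lambda(z,\mu(z))-y_T\in\cN .
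\]
We have $\Delta(z_*)=0$. Also $D\Delta(z_*)=\pi\,\partial_z\Lambda$ is onto $\cN$, because $D\Lambda$ is onto $Z$. Let $J:\cN\to Z$ be a linear right inverse of it. Choose $\rho>0$ so small that $|\Delta(z_*+J\xi)-\xi|\le\rho/2$ for $|\xi|\le\rho$, and put $\Sigma=\{z_*+J\xi:|\xi|\le\rho\}$.

If $\eta$ is small, then for any $\Phi$ as in the statement the map
\[
\xi\mapsto\xi-\Delta\big(\Phi(z_*+J\xi)\big)
\]
is continuous from the ball $|\xi|\le\rho$ to itself. Brouwer's theorem gives a fixed point. For the corresponding $z$ we have $\Delta(\Phi(z))=0$, which says that $\Phi(z)$ is joined to $y_T$.
\end{proof}

\section{Concluding remarks}\label{s5}

We have obtained the following for equation \eqref{eq} with any one of the inputs $g_2$, $g_3$, $h_2$, $h_3$.
\begin{description}
\item[(i)] For $d\ge3$ there is no critical length, no minimal time and no restriction on the size of the states.
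\item[(ii)] For $d\ge4$ the trajectories that join two given states are dense in $L^p((0,L)\times(0,T))$ exactly when $p<d$.
\end{description}
The inputs are large and highly oscillating, even when the states are small.

For $d=2$ the integrable structure can forbid global controllability. We show this for the input $h_2$ of \cite{CRZ}. As in the proof of Theorem B in \cite{ZL}, we follow an eigenvalue of the Lax operator.

\begin{prop}\label{obst}
Let $j=2$ and $f=by+y^2/2$ with $b\le0$. Let $L>0$ and $0\le\va\in C_c^\infty(0,L)$, $\va\ne0$. For large $N$, no trajectory joins $0$ to $N\va$, in any time.
\end{prop}

\begin{proof}
Along a trajectory, $q=-(y+b)/6$ satisfies $q_t=6qq_x-q_{xxx}$, $q(0,t)=-b/6\ge0$ and $q_{xx}(L,t)=0$. Let $\lambda(t)$ be the lowest eigenvalue of $-\partial_x^2+q$ with the conditions $\psi(0)=\psi_x(L)=0$. Let $\psi$ be a real normalized eigenfunction, and put $P=\psi^2$. The eigenvalue is simple and $q\in C^1(I;L^2)$, so $\lambda'=\int q_tP\,dx$. From $P_{xxx}=4(q-\lambda)P_x+2q_xP$ one obtains
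\[
q_tP=\partial_x\big[-q_{xx}P+q_xP_x-(q+2\lambda)P_{xx}+4(q+2\lambda)(q-\lambda)P\big].
\]
Since $P_{xx}=2\psi_x^2+2(q-\lambda)P$, this gives
\[
\lambda'=2(q(L)+2\lambda)(q(L)-\lambda)\psi(L)^2+2(q(0)+2\lambda)\psi_x(0)^2\ge m(t)\lambda,
\]
where $m=(2q(L)-4\lambda)\psi(L)^2+4\psi_x(0)^2$ is bounded. So $\lambda$ stays positive if it starts positive. It is positive for $y=0$, and negative for $y=N\va$ when $N$ is large.
\end{proof}

The argument fails for $b>0$, which is the case considered in \cite{CRZ}. We have not settled that case.

\begin{open}
Is \eqref{eq}, \eqref{N} with $f=y+y^2/2$ globally exactly controllable by $h_2$ alone?
\end{open}

The Wiener algebra and the separation of the top degree in \eqref{int} both use that $f$ is a polynomial, and our compactness arguments give no bound on the input.

\begin{open}
For which smooth functions $f$ does Theorem \ref{main} hold? How does the smallest admissible input grow as $T\to0$ or as the states become large?
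\end{open}

\section{Appendices}

\subsection{Proof of Lemma \ref{res}}

Write $s=\kappa^3$ with $|\arg\kappa|<\pi/6$. The roots of $\lambda^3+s=0$ are $\lambda_0=-\kappa$ and $\lambda_\pm=\kappa e^{\pm i\pi/3}$. They satisfy $\operatorname{Re}\lambda_0\le-\frac{\sqrt3}2|\kappa|$ and $\operatorname{Re}\lambda_\pm\ge0$. The function
\[
\Gamma(x)=\frac{e^{\lambda_0x}}{3\lambda_0^2}\quad(x>0),\qquad\Gamma(x)=-\sum_\pm\frac{e^{\lambda_\pm x}}{3\lambda_\pm^2}\quad(x<0)
\]
solves $s\Gamma+\Gamma'''=\delta_0$, and $|\Gamma^{(l)}|\le|\kappa|^{l-2}$ for $l=0,1,2$.

Extend $G$ and $F$ by zero. A particular solution of the first problem is $\rho_0=\Gamma*G$, and $|\rho_0^{(l)}|\le|\kappa|^{l-2}\|G\|_{L^1}$. For the second problem take $\rho_0=-\Gamma'*F$. Then $\rho_0''+F=s\Gamma*F$, so
\[
|\rho_0|+|\kappa|^{-1}|\rho_0'|+|\kappa|^{-2}|\rho_0''+F|\le3|\kappa|^{-1}\|F\|_{L^1}\qquad\text{on }(0,L).
\]
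The general solution is $\rho_0+c_0e^{\lambda_0x}+\sum_\pm c_\pm e^{\lambda_\pm(x-L)}$, and the three exponentials are bounded by $1$ on $[0,L]$. The conditions at $L$ have orders $l$ and $l+1$, with $l=1$ if $j=2$ and $l=0$ otherwise. Divide each condition by the corresponding power of $\kappa$. The matrix of the system for $(c_0,c_+,c_-)$ becomes
\[
\begin{pmatrix}
1&e^{-\lambda_+L}&e^{-\lambda_-L}\\
(-1)^le^{\lambda_0L}&e^{il\pi/3}&e^{-il\pi/3}\\
(-1)^{l+1}e^{\lambda_0L}&e^{i(l+1)\pi/3}&e^{-i(l+1)\pi/3}
\end{pmatrix}.
\]
Its entries are bounded, and its determinant tends to $-i\sqrt3$ as $|s|\to\infty$. So its inverse is bounded and holomorphic for $\operatorname{Re}s\ge\gamma_0$, if $\gamma_0$ is large. The right-hand side is $O(|\kappa|^{-2}\|G\|_{L^1})$ in the first problem. In the second it is $O(|\kappa|^{-1}\|F\|_{L^1}+|\kappa|^{-2}|F(L)|)$, where the last term occurs only for $j=2$. This proves the three estimates.

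If $F_n\rightharpoonup0$, the functions $\Gamma'*F_n$ are uniformly Lipschitz and tend to zero pointwise, hence uniformly on $[0,L]$. The right-hand side of the system tends to zero as well. \qed

\subsection{Proofs of Lemmas \ref{lwp} and \ref{smooth}}

\begin{proof}[Proof of Lemma \ref{lwp}]
The map $y\mapsto G=-(f(y)+cy)_x$ is a continuous polynomial from $Y(I)$ to $H^1(I;L^2)$. The value $G(t_0)$ is fixed by the initial state, and $\|G_t\|_{L^1(I';L^2)}\le|I'|^{1/2}\|G_t\|_{L^2(I';L^2)}$ on any subinterval $I'$. Proposition \ref{wp}(ii) and the contraction mapping principle give a solution on an interval whose length depends only on the norms of the data. Uniqueness follows from Lemma \ref{energy}, applied to the difference of two solutions. If a solution exists on $I$, the same contraction solves the linearized problem on $I$ in finitely many steps. The implicit function theorem then gives openness and $C^1$ dependence.

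For the continuation criterion, let $\ell\in X(I)$ solve $\ell_t+\ell_{xxx}=0$ with zero initial value and boundary data $\mathbf g'$. Then $v=y_t-\ell$ has homogeneous boundary data and satisfies the equation of Lemma \ref{energy} with
\[
G=0,\qquad F=(f'(y)+c)(v+\ell)+c'y .
\]
We may take $m=n=C(1+\|y\|_\infty^{d-1})$, which is bounded in $L^2$ by hypothesis. Gronwall's lemma bounds $y_t$ in $X$. This bounds $y$ in $L^\infty_tH^1_x$, and then in $L^\infty_tH^3_x$ by the equation. So the solution can be continued.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Take $t_0=0$, and put $r=y-u$ and $v=r_t$. Then $v$ satisfies the equation of Lemma \ref{energy} with $G=0$, $\beta=0$ and
\[
F=f'(y)v+(f'(y)-f'(u))u_t .
\]
Take $\ell=u_t$, $m=\|f'(y)\|_\infty$ and $n=\|f'(y)-f'(u)\|_\infty\le C(\|r\|_\infty+\|r\|_\infty^{d-1})$. We obtain
\[
e'+2\|v_x\|^2\le a(t)e+Cn^2,\qquad\|a\|_{L^1(I)}\le C,\qquad\|n\|_{L^2(I)}\le C\delta .
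\]
We have no bound on $e(0)$, so we use a weight in time. The equation gives $v=-S_{xxx}$, where
\[
S=r+\int_0^x\!\!\int_0^{x'}\big(f(y)-f(u)\big)\,dx''dx' .
\]
Here $\|S\|\le C(1+\|r\|_\infty^{d-1})\|r\|$, so $\|S\|_{L^2(I;L^2)}\le C\delta$. The Gagliardo--Nirenberg inequality gives $\|v\|^2\le C\|v_x\|^{3/2}\|S\|^{1/2}+C\|S\|^2$. By Young's inequality, $4t^3e\le t^4\|v_x\|^2+C\|S\|^2$. Hence
\[
(t^4e)'+t^4\|v_x\|^2\le a\,t^4e+C(n^2+\|S\|^2),
\]
and Gronwall's lemma gives $\|r_t\|_{X([t_1/2,t_1])}\le C\delta$.

At some time in $[t_1/2,t_1]$ we have $\|r\|_\infty\le C\delta$. Integrating $r_t$ from that time gives $\|r(t_1)\|_\infty\le C\delta$. At $t=t_1$ the equation now yields $\|r_{xxx}\|\le C\delta+C\|r\|_{H^1}$. Interpolating $H^1$ between $L^2$ and $H^3$ finishes the proof.
\end{proof}

\end{document}
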